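\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\CP}{\mathsf{C_{=}P}}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\title{Zariski density and the complexity of recognizing trivial Jones polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We introduce a family of tangles, called switches, whose Kauffman brackets
are shown to fill out a whole projective space over $\Q(t)$. The proof
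starts from the Zariski density of quantum representations of braid groups
and turns it into exact surjectivity by a local--global principle. We deduce
that deciding whether a knot has Jones polynomial $1$ is complete for the
counting class $\CP$, even for knots known to be nontrivial and ribbon.
Thus, unless the polynomial hierarchy collapses, neither the triviality nor
the nontriviality of the Jones polynomial admits short certificates.
\end{abstract}

\section{Introduction and statements}

We prove a surjectivity theorem for the Kauffman bracket of tangles, and use
it to determine the computational complexity of deciding whether the Jones
polynomial $V_K(t)$ of a knot equals $1$. Our use of Zariski density parallels that of Funar
\cite{F} (see also Masbaum and Reid \cite{MR}). He considers all Galois
conjugates of a quantum representation at once, shows that the image is
Zariski dense and remains so on deep normal subgroups, and obtains
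surjections onto finite groups by strong approximation. For us the deep
subgroups are groups of Brunnian braids. We need equalities
over $\Q(t)$ rather than congruences, and obtain them from a local--global principle
involving all specializations of $t$ on the unit circle.

Much is known about computing $V_K$. Jaeger, Vertigan and Welsh \cite{JVW}
proved that evaluating the Jones polynomial is $\#\mathsf P$-hard. Kuperberg
\cite{Ku}, building on the density theorem of Freedman, Larsen and Wang
\cite{FLW}, proved the same for approximating it at principal non-lattice
roots of unity. Density only produces approximate gates, and these results
say nothing about the identity $V_K=1$. We know of no earlier hardness result
for testing it. Indeed, the Jones unknot conjecture, verified up to 24
crossings in \cite{TS}, would identify this problem with unknot recognition,
which lies in $\mathsf{NP}\cap\mathsf{coNP}$ by \cite{HLP,La}. The closest
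earlier constructions use exact identities between brackets of particular
tangles. They give links with the polynomial of an unlink \cite{EKT}, and
knots with $V_K\equiv 1$ modulo powers of $2$ or $3$ \cite{EF,Pa}.

We fix some terminology, referring to \cite{KL} for skein theory. Tangles are
framed and unoriented, and skein spaces are taken over $\Q(A)$. Set
\[ t=A^{-4},\quad \delta=-A^2-A^{-2},\quad \Delta=\delta^2-1=t+1+t^{-1},\quad
\Lambda=\Z[t^{\pm1}],\quad \K=\Q(t). \]
A knot diagram of writhe $0$ has $V_K=\langle K\rangle/\delta$. A \emph{band}
is a pair of parallel strands. The identity of a band is the sum of the
Jones--Wenzl idempotent $1-e/\delta$ and of $e/\delta$, where $e$ is a cap
followed by a cup. We call the band \emph{open} in the first term and
\emph{cut} in the second. Both idempotents slide along the band, and a skein
vanishes if an open band runs into a cap. If some boundary bands of a ball are
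made open, the crossingless matchings with no cap on these bands give a basis
of the resulting skein space. The gluing pairing on this space is
nondegenerate.

\begin{definition}
Let $\tau$ be a crossingless matching of $2m\geq2$ points. Mark on the equator
of a ball the ends of two adjacent bands $I$ and $O$, followed by these $2m$
points. A tangle $T$ with this boundary is a \emph{$\tau$-switch} if:
\begin{enumerate}
\item[(S1)] the two ends of $I$ are joined by an arc of $T$;
\item[(S2)] when $O$ is capped off, $T$ becomes isotopic to the crossingless
tangle formed by $\tau$ and a cap on $I$.
\end{enumerate}
We refer to the isotopy in {\rm(S2)} as the \emph{collapse} of $T$. The
\emph{active part} $[T]$ is the skein obtained from $T$ by making $I$ and $O$
open.
\end{definition}

Active parts are defined over $\K$, in the following sense. Let $\tau_0$
consist of $\tau$ and caps on $I$ and $O$. For a matching $\pi$, let
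$\ell(\pi)$ count the circles obtained by gluing $\pi$ to the mirror image of
$\tau_0$. Let $\mathcal S$ be the $\K$-span of the skeins
$\delta^{\ell(\tau_0)-\ell(\pi)-1}\pi$. A saddle move changes the number of
circles by one, and $\delta\in A^2\K$. Hence the operators $e_i/\delta$
preserve $\mathcal S$, and the state sum puts every tangle in
$A^j\mathcal S$ for some $j$. Cutting $O$ in a switch gives $\tau_0/\delta$,
so switches lie in $\mathcal S$ itself. We denote by $E_\tau$ the image of
$\mathcal S$ under the idempotents which make $I$ and $O$ open.

\begin{theorem}\label{surj}
For every $\tau$ and every $\omega\in E_\tau$ there is a $\tau$-switch $T$
such that $[T]=c\,\omega$ with $c\in\K^\times$.
\end{theorem}

For a Boolean circuit $C$, let $N_j$ be the number of inputs with output $j$
and put $\gap(C)=N_0-N_1$. Theorem \ref{surj} lets us encode this number in a
knot.

\begin{theorem}\label{knots}
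There is a polynomial time algorithm which converts a Boolean circuit $C$ into
a diagram of a nontrivial ribbon knot $K_C$ with
\[ V_{K_C}(t)=1+\gap(C)\,P_C(t), \]
where $P_C$ is a product of factors from a fixed finite subset of $\K^\times$.
\end{theorem}
\begin{proof}
As in \cite{FLW}, a register consists of four strands. Let $q_0$ be two
adjacent cups and $q_1=(1-e_1/\delta)(e_2/\delta)q_0$. These skeins are
orthogonal, with norms $\delta^2$ and $\Delta/\delta^2$ in $\K^\times$. The
band formed by the first two strands is cut in $q_0$ and open in $q_1$. Tying
a $0$-framed trefoil in this band therefore fixes $q_0$ and multiplies $q_1$
by a normalized colored Jones polynomial $J\in\Lambda\setminus\{0\}$.

A \emph{gate} is a $4\times4$ matrix $\Gamma$ over $\K$. It acts on two
adjacent registers through
\[ \Theta_\Gamma=\sum_{x,y\in\{0,1\}^2}
\frac{\Gamma_{yx}}{\langle q_x,q_x\rangle}\;q_y\,\overline{q_x}, \]
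where the bar denotes reflection. Since
$q_{00}\overline{q_{00}}=e_1e_3e_5e_7$, this element belongs to the
$\K$-algebra generated by the $e_i/\delta$. Let $\tau$ be the identity on
eight strands and let $\iota$ be an open band joining $I$ to $O$. Then
$\iota\otimes\Theta_\Gamma\in E_\tau$, and Theorem \ref{surj} gives a switch
$T_\Gamma$ with $[T_\Gamma]=c_\Gamma\,\iota\otimes\Theta_\Gamma$ and
$c_\Gamma\in\K^\times$.

We fix such switches once and for all for the following finitely many gates:
the gates $q_x\mapsto q_{h(x)}$ for all maps $h:\{0,1\}^2\to\{0,1\}^2$, a gate
sending $q_0$ to $q_0+q_1$ in the first register, and the gate which
multiplies $q_1$ by $-1/J$ in the first register and fixes $q_0$.

Start with polynomially many registers in the state $q_0$. Put the input
registers in the state $q_0+q_1$, and compute $C$ into the first register. Tie
the trefoil in that register, apply the gate with entry $-1/J$, and reset all
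registers to $q_0$. This multiplies the initial state by $\gap(C)$. Close the
diagram at the top by joining the strands $(2,3),(4,5),\ldots$ and the first
strand to the last. Without its gates the diagram would be a $0$-framed
unknot, because the knotted band ends in a cup.

Now replace every gate $\Gamma$ by $T_\Gamma$. Connect the switches
cyclically, each $O$ to the $I$ of a neighbor in the sequence, by bands which
run in front of the diagram and do not cross each other. Call the result
$K_C$.

If one connecting band is replaced by a cap and a cup, all the switches
collapse in turn, leaving a $0$-framed unlink of two components. By (S1) the
cap and the cup lie on different components. Thus $K_C$ is a band sum of this
unlink, so it is a ribbon knot and its writhe is $0$. The term of
$\langle K_C\rangle$ in which this band is cut equals $\delta$. In the other
term all connecting bands are open, since a switch with $I$ open and $O$ cut
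vanishes. The bands $\iota$ then close up to a split circle of value $\Delta$.
Therefore
\[ V_{K_C}=1+\gap(C)P_C,\qquad P_C=\Delta\prod c_\Gamma, \]
where the product runs over the gates used.

If $N_1=0$, then $V_{K_C}\neq1$ and $K_C$ is nontrivial. Suppose $N_1\neq0$.
The knot $K_C$ is a satellite of the trefoil. Its pattern $K'$ is the same
diagram with the trefoil untied, viewed in the complement of a meridian of
that band. Inserting $n$ full twists in the band gives a knot with Jones
polynomial $1+(N_0-t^{\pm2n}N_1/J)P_C$. This depends on $n$, so $K'$ does not
lie in a ball of the solid torus. The companion torus is then incompressible,
and $K_C$ is nontrivial.
\end{proof}

The class $\CP$ consists of the zero sets of $\mathsf{GapP}$ functions, that
is, of differences of two $\#\mathsf P$ functions. It contains
$\mathsf{coNP}$, and deciding whether $\gap(C)=0$ is complete for it
\cite{Wa,FFK}.

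\begin{corollary}\label{complete}
Deciding from a knot diagram whether $V_K=1$ is $\CP$-complete under
polynomial time many-one reductions. It remains $\CP$-hard for nontrivial
ribbon knots. If it belongs to $\mathsf{NP}$, to $\mathsf{coNP}$, or to any
level of the polynomial hierarchy, then the hierarchy collapses.
\end{corollary}
\begin{proof}
Hardness is Theorem \ref{knots}. By the state sum, the coefficients of $V_K-1$
are given by a $\mathsf{GapP}$ function of the diagram and the exponent. The
sum of their squares is again in $\mathsf{GapP}$ \cite{FFK}, so the problem
lies in $\CP$. Finally
$\mathsf{PH}\subset\mathsf P^{\#\mathsf P}\subset\mathsf{NP}^{\CP}$. The first
inclusion is Toda's theorem \cite{To}, and for the second one guesses the
answers of the oracle and verifies them.
\end{proof}

\begin{corollary}
The following problems are $\CP$-hard for knots $K$:
\begin{enumerate}
\item deciding whether $V_K=V_{K_0}$, for any fixed knot $K_0$;
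\item approximating the span of $V_K$ within any multiplicative factor;
\item deciding whether $V_K(z)=1$, for any fixed $z\in\C^\times$ outside a
certain finite set.
\end{enumerate}
\end{corollary}
\begin{proof}
For the first problem use $K_C\#K_0$. For the second, the relations $V_K(1)=1$
and $V_K'(1)=0$ show that the span vanishes only when $V_K=1$. For the third,
exclude the zeros and poles of $\Delta$ and of the $c_\Gamma$.
\end{proof}

\begin{remark}
Theorem \ref{knots} is unconditional. When $\gap(C)=0$ it yields a nontrivial
knot with $V_K=1$, so it is incompatible with the Jones unknot conjecture, and
with the proof of that conjecture claimed in \cite{CC}. We give no bound on
the size of the switches $T_\Gamma$.
\end{remark}

\begin{remark}
Several devices below have antecedents. Commutators which become trivial when
one strand is removed are familiar from the work of Stanford \cite{St} and
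Habiro \cite{Ha}. Implementing weights by gadgets is standard for the Tutte
polynomial \cite{JVW,GJ}. The idea of adding amplitudes at the price of a
fixed factor comes from quantum computation \cite{CW}.
\end{remark}

\section{Proof of Theorem \ref{surj}}

The density theorem we use is due to Kuperberg and Ming.

\begin{proposition}[\cite{KM}, Theorem 1.2]\label{KM}
Let $A$ be transcendental, and let $\mathcal V\neq0$ be the skein space of a
ball with $n$ boundary points colored by Jones--Wenzl idempotents. Then the
pure braid group on $n$ strands has Zariski dense image in $PGL(\mathcal V)$.
\end{proposition}

A switch with $m=1$ is called \emph{elementary}. Its last two boundary points
form a third band $R$. For $n\in\Z$, let $Y_n$ be the elementary switch made
of a band from $R$ to $O$ and a cap on $I$, one strand of which makes $n$ full
twists with the band. For one direction of twisting, which we call positive,
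a full twist of a strand with an open band has eigenvalues $t^{-1}$ and $t^2$.
They correspond to the total colors $3$ and $1$. The projector on color $1$ is
$\delta/\Delta$ times the graph in which the strand absorbs the band and emits
it again. Since $[Y_0]=0$, we find
\begin{equation}\label{Y}
\vv:=[Y_1]=(t-1)\,\delta\,\varpi,\qquad
[Y_n]=\frac{t^{2n}-t^{-n}}{t^2-t^{-1}}\;\vv,
\end{equation}
where $\varpi$ is the trivalent vertex with three open bands.

For $m=1$ the space $E_\tau$ has the basis $\ee,\vv$, where $\ee$ consists of
an open band from $I$ to $O$ and a cap on $R$. We write
\[ [T]=a(T)\,\ee+b(T)\,\vv. \]
When $b(T)\neq0$, the ratio $a(T)/b(T)$ is the \emph{slope} of $T$. Let
$S\subset\K$ be the set of slopes of elementary switches. It contains $0$, the
slope of $Y_1$.

Density gives the first of the two steps of the proof.

\begin{proposition}\label{affine}
For every $\tau$ there are a basis $V_1,\ldots,V_k$ of $E_\tau$ and a vector
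$W\in E_\tau$ with the following property. For all $r_1,\ldots,r_k\in S$, some
$\tau$-switch has active part $c\,(W+\sum_ir_iV_i)$ with $c\in\K^\times$.
\end{proposition}

The second step is arithmetic.

\begin{proposition}\label{slopes}
We have $S=\K$.
\end{proposition}

Theorem \ref{surj} follows by taking for the $r_i$ the coordinates of
$\omega-W$.

\section{Proof of Proposition \ref{affine}}

Choose an arc of $\tau$ with adjacent endpoints, and regard these endpoints as
a band $R$. We build a $\tau$-switch $P$ from elementary switches
$T_1,\ldots,T_k$ and a nonempty finite list of \emph{tips}. A tip $\nu$
consists of an elementary switch $G_\nu$, a \emph{type} in $\{0,\ldots,k\}$,
and a braid $f_\nu$ described below. It is also declared \emph{plain} or
\emph{twisted}. Each nonzero type occurs at most once, and only when $k\geq2$.
The tangle $P$ has three horizontal layers.

\medskip\noindent
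\emph{The top layer} contains the following pieces, side by side.
\begin{itemize}
\item The chain $T_k,\ldots,T_1$, with the band $O$ of $T_j$ joined to the band
$I$ of $T_{j+1}$. From it descend the band $O$ of $T_k$, the bands $R$ of the
$T_j$, renamed $y_j$, and the band $I$ of $T_1$, renamed $x$.
\item The switches $G_\nu$. From $G_\nu$ descend its bands $I,O,R$, renamed
$p_\nu,u_\nu,g_\nu$.
\item The other $m-1$ arcs of $\tau$, from which descend $2m-2$ strands.
\end{itemize}

\noindent
\emph{The bottom layer} connects these to the boundary of $P$.
\begin{itemize}
\item Each $u_\nu$ ends in a cup.
\item The band $O$ continues to the boundary. So do the $2m-2$ strands, which
run behind everything else.
\item The bands $y_j$, $x$, $g_\nu$ and the boundary band $R$ are attached to a
flat disc $H$. This means that consecutive bands are joined by arcs of
$\partial H$.
\item The bands $p_\nu$ run in front of everything else to a second flat disc,
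to which the boundary band $I$ is also attached. If $\nu$ is twisted, $p_\nu$
makes one extra positive full twist with $O$ just before reaching this disc.
\end{itemize}

\noindent
\emph{The middle layer} is the product of the braids $f_\nu$. Let
$\mathcal P_k$ be the pure braid group whose strands are the bands
$O,y_k,\ldots,y_1,x,p,g$, the two strands of $u$, and the $2m-2$ other strands.
Let $\mathcal N_k\subset\mathcal P_k$ be the normal subgroup of braids which
become trivial whenever one of these $k+4$ bands is deleted. If $\nu$ has type
$0$, then $f_\nu\in\mathcal N_k$, with $(p,u,g)=(p_\nu,u_\nu,g_\nu)$. If $\nu$
has type $i\neq0$, then $f_\nu\in\mathcal N_{k-1}$, and it involves the $y_j$
with $j\neq i$. The strands not involved in $f_\nu$ pass in front of it.

\medskip
Let $U_k(f)$ denote $[P]$ when there is a single tip, plain, of type $0$ and
with braid $f\in\mathcal N_k$, and when all the elementary switches are $Y_1$.
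Write $a_j=a(T_j)$, $b_j=b(T_j)$ and $\varepsilon_\nu=b(G_\nu)$. The tip of
type $i\neq0$, if there is one, is numbered $i$.

\begin{lemma}\label{expand}
The tangle $P$ is a $\tau$-switch, and
\begin{equation}\label{expansion}
[P]=\sum_{i}\varepsilon_i\,a_i\Big(\prod_{j\neq i}b_j\Big)V_i
+\Big(\prod_jb_j\Big)\sum_{X\neq\emptyset}
\Big(\prod_{\nu\in X}\varepsilon_\nu\Big)W_X .
\end{equation}
Here $i$ runs over the nonzero types which occur, and $X$ over sets of tips.
The vectors $V_i,W_X\in E_\tau$ do not depend on the $T_j$ and $G_\nu$. If the
tip $i$ is plain, then $V_i=U_{k-1}(f_i)$. If it is twisted, then $V_i$ is
obtained from $U_{k-1}(f_i)$ by a positive full twist of $I$ with $O$. For a
plain tip $\nu$ of type $0$ we have $W_{\{\nu\}}=U_k(f_\nu)$.
\end{lemma}
\begin{proof}
Property (S1) is inherited from the $G_\nu$. Cap off $O$ and pull the cap to
the top. This deletes $O$ from the middle layer, so all $f_\nu$ become trivial.
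Then $T_k,\ldots,T_1$ collapse in turn, and each $G_\nu$ collapses because
$u_\nu$ ends in a cup. The bands $x,y_j,p_\nu,g_\nu$ are now capped and
retract into the two discs. This proves (S2).

Make $I$ and $O$ open, and expand each $u_\nu$ at its upper end. Suppose that
$u_\nu$ is cut. Then $G_\nu$ collapses, the bands $p_\nu$ and $g_\nu$ retract,
and $f_\nu$ becomes trivial. What remains of $u_\nu$ is a trivial circle, which
cancels the factor $1/\delta$. So the tip $\nu$ is erased, with coefficient $1$.

Suppose instead that $u_\nu$ is open. If a band involved in $f_\nu$ is cut, we
pull its two halves out of the middle layer. Then $f_\nu$ becomes trivial, the
open band $u_\nu$ meets its cup, and the term vanishes. Hence all bands
involved in $f_\nu$ are open, and $G_\nu$ contributes $\varepsilon_\nu\vv$.

Let $X$ be the set of tips with $u_\nu$ open. If $X$ is empty, then $I$ is
capped and the term vanishes. Otherwise $x$ is open. A switch with $I$ open and
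$O$ cut vanishes, so all bands along the chain are open, and $T_j$ contributes
$a_j\ee+b_j\vv$. Choosing $\vv$ for every $j$ gives the second sum in
(\ref{expansion}). Choosing $\ee$ at $T_i$ deletes $y_i$, which kills every tip
in $X$ whose type is not $i$. Thus $\ee$ can be chosen at most once, and then
$X=\{i\}$. The remaining diagram has a chain of length $k-1$ and one tip, and
it is the one described in the statement.

Finally, take all $T_j=Y_1$, with $G_\nu=Y_1$ for $\nu\in X$ and $G_\nu=Y_0$
otherwise. Then
\begin{equation}\label{mobius}
[P]=\sum_{\emptyset\neq X'\subset X}W_{X'},
\end{equation}
so $W_X\in E_\tau$ by induction on $|X|$.
\end{proof}

Let $\mathcal V$ be the skein space of a ball whose boundary points are the
strands of $\mathcal P_k$, with the $k+4$ bands open. Let $\rho$ be the
representation of $\mathcal P_k$ on $\mathcal V$. Doubling the bands also maps
$\mathcal P_k$ to a Temperley--Lieb algebra over $\Z[A^{\pm1}]$. Let
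$\mathcal N_k(r)$ be the group of those $f\in\mathcal N_k$ whose image in this
algebra is congruent to $1$ modulo $(t^3-1)^r$.

\begin{lemma}\label{dense}
For every $r$, the image of $\mathcal N_k(r)$ is Zariski dense in
$PGL(\mathcal V)$.
\end{lemma}
\begin{proof}
Call a normal subgroup of $\mathcal P_k$ \emph{large} if its image is Zariski
dense. By Proposition \ref{KM} and the simplicity of $PGL(\mathcal V)$, this
holds as soon as the subgroup contains an element which is not scalar on
$\mathcal V$. In particular the commutator of two large subgroups is large, and
hence so is their intersection.

The kernel of the deletion of a band contains a full twist of that band with a
strand of $u$. Both eigenvalues $t^{-1}$ and $t^2$ occur on $\mathcal V$,
because the remaining strands can have total color $1$ or $3$. So these kernels
are large, and so is $\mathcal N_k$.

Let $\mathcal C$ be the normal subgroup of braids whose image is congruent to a
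power of $A$ modulo $t^3-1$. If $\sigma$ crosses the two strands of $u$, then
\[ \sigma^6=A^6\Big(1+\frac{t^6-1}{\delta}\,e\Big). \]
Since $\delta=-A^2(1+t)$, this braid lies in $\mathcal C$. It is not scalar on
$\mathcal V$, so $\mathcal C$ is large. For $r\geq2$, the $r$-th term of the
lower central series of $\mathcal C$ is large and is congruent to $1$ modulo
$(t^3-1)^r$. Its intersection with $\mathcal N_k$ is large as well.
\end{proof}

\begin{lemma}\label{coefficient}
Let $\varphi$ be a nonzero linear form on $E_\tau$. Then there is a nonzero
linear form $\psi$ on $\mathrm{End}(\mathcal V)$ such that
$\varphi(U_k(f))=\psi(\rho(f))$ for all $f\in\mathcal N_k$.
\end{lemma}
\begin{proof}
Represent $\varphi$ by a skein in the complementary ball, with $I$ and $O$ open.
By the proof of Lemma \ref{expand} we may make all $k+4$ bands open. Then
$\varphi(U_k(f))=\xi(\rho(f)\eta)$, where $\xi$ is the top layer and $\eta$ is
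the bottom layer glued to $\varphi$.

Up to a nonzero factor, $\xi$ is a disjoint union of arcs and of two trivalent
trees with open edges, so $\xi\neq0$. The disc $H$ is a morphism from the band
$R$ to $k+2$ open bands. It is nonzero both for $R$ cut and for $R$ open, being
a matching with no cap on an open band. These two summands of $R$ are
non-isomorphic simple objects of a semisimple category, so the morphism is split
injective. The rest of the bottom layer consists of a cup and of crossings,
which are split injective too. Hence $\eta\neq0$.
\end{proof}

\noindent
\emph{End of the proof of Proposition \ref{affine}.} Take
$k=\dim E_\tau\geq2$. By Lemmas \ref{dense} and \ref{coefficient}, no nonzero
linear form vanishes on all the vectors $U_{k-1}(f)$. So we can choose
$f_1,\ldots,f_k\in\mathcal N_{k-1}$ such that the $V_i=U_{k-1}(f_i)$ form a
basis. Use one plain tip of each type $i=1,\ldots,k$, with braid $f_i$ and
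$G_i=Y_1$. If $T_i$ has slope $r_i$, then (\ref{expansion}) becomes
$[P]=b_1\cdots b_k\,(W+\sum_ir_iV_i)$, where $W=\sum_XW_X$. \qed

\section{Proof of Proposition \ref{slopes}}

From now on $m=1$. Let $\mathcal E$ be the set of the values $b(T)$ for
elementary switches $T$. It contains $0$ and $1$. Since $b$ is linear, there is
a nonzero $d_0\in\Lambda$ such that $d_0b$ takes values in $\Z[A^{\pm1}]$ on
skeins with coefficients in $\Z[A^{\pm1}]$. In particular
$\mathcal E\subset d_0^{-1}\Lambda$.

Cross the two strands of $R$, and add the kink which compensates for this
crossing on a cap. This operation preserves switches, fixes $a$, and multiplies
$b$ by $-t^{\pm1}$. So $\mathcal E$ and $S$ are stable under multiplication by
$-t^{\pm1}$.

By Lemmas \ref{dense} and \ref{coefficient} we can fix $f\in\mathcal N_3$ with
\[ U_3(f)=\alpha\,\ee+\beta\,\vv,\qquad \alpha\beta\neq0. \]
We also fix $f^*\in\mathcal N_4(r)$ such that the $\vv$-coordinate $w$ of
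$U_4(f^*)$ is nonzero. Both $\beta$ and $w$ belong to $\mathcal E$. Since
$U_4(1)=0$, the element $d_0w$ is divisible by $(t^3-1)^r$. We take $r$ so large
that $w$ vanishes at the cube roots of unity. Put $M=w\mathcal E$.

\begin{lemma}\label{scalars}
\begin{enumerate}
\item We have $M\mathcal E\subset\mathcal E$, $MM\subset M$ and
$w\in M\subset\mathcal E\cap\Lambda$.
\item The set $M_0=M\cap(-M)$ contains a nonzero element. It is stable under
multiplication by $M$ and by $\pm t^{\pm1}$.
\item For every $z\in\C$ with $|z|=1$ there is a nonzero $\zeta\in M$ with
$|\zeta(z)|<1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $k=4$, one plain tip of type $0$ with braid $f^*$ and switch $G$, and
$T_2=T_3=T_4=Y_1$. Then (\ref{expansion}) gives $b(P)=w\,b(G)\,b(T_1)$. This
proves the first claim, apart from $M\subset\Lambda$. For that, note that all
powers of an element of $M$ lie in $d_0^{-1}\Lambda$, and $\Lambda$ is a unique
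factorization domain.

By (\ref{Y}) we have $b(Y_{-2})=-t^{-2}b(Y_2)\neq0$. Thus $w\,b(Y_2)\in M_0$, and
the stability properties are clear.

If $z^3=1$, take $\zeta=w$. Otherwise $|b(Y_n)(z)|=|z^{3n}-1|/|z^3-1|$ is
arbitrarily small for suitable $n\geq1$, and we take $\zeta=w\,b(Y_n)$.
\end{proof}

Let $\mathcal O\subset\K$ be the ring obtained from $\Lambda$ by inverting the
nonzero elements of $M$. Every nonzero element of $\mathcal E$ is a unit of
$\mathcal O$. So are $1-t$, $1+t$ and $1+t^2$, because they divide $w\,b(Y_4)$.

\begin{lemma}\label{alpha}
The element $\alpha$ is a unit of $\mathcal O$.
\end{lemma}
\begin{proof}
In the switch which defines $U_3(f)$, join $I$ to $O$ and cap off $R$. The band
$p$ now continues through $I$ to $O$. The term of the bracket in which this band
is open equals $\alpha\Delta\delta$.

Remove the ball containing the switch $G=Y_1$ of the tip. This leaves a tangle
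$G^*$ in the complementary ball, with boundary bands $u,p,g$. We claim that
$G^*$ is an elementary switch when these bands are called $I,O,R$, in that order.
The strands of $u$ are joined by the cup, which is (S1). A cap on $p$ can be
pulled along the whole band, up to the chain. This makes $f$ trivial and
collapses the chain, leaving just a cap on $u$ and a cap on $g$. This is (S2).

Consequently $\alpha\Delta\delta$ is also the pairing of $[Y_1]=\vv$ with
$b(G^*)\vv$. The theta graph with open edges has value
$\Delta(t+t^{-1})/\delta$, and twisting its edges or vertices only introduces a
factor $\pm A^j$. Using (\ref{Y}) we obtain
\[ \alpha=\pm A^j\,(t-1)^2\,(t+t^{-1})\,b(G^*). \]
As $\alpha\in\K^\times$, the factor $A^j$ is a power of $t$ and $b(G^*)\neq0$. So
all the factors are units of $\mathcal O$.
\end{proof}

We can now subtract slopes exactly. The price is a denominator $B$, which can be
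made small at any chosen point of the unit circle.

\begin{lemma}\label{adder}
Let $|z|=1$ and let $\mu\in M$ be nonzero. There are a nonzero $B\in\mu\Lambda$
with $|B(z)|<1$ and an element $s_B\in\K$ such that
\[ \frac{s-s'}{B}+s_B\in S\qquad\text{for all } s,s'\in S. \]
\end{lemma}
\begin{proof}
Take $k=4$ and nine tips. For $i=1,\ldots,4$, the tip $i$ has type $i$ and braid
$f$, and it is twisted when $i$ is even. The tips $5,\ldots,9$ are plain, of type
$0$, with braid $f^*$. A positive full twist of two open bands has eigenvalue
$t^4$ in total color $0$ and $t^2$ in total color $2$. Hence
\[ V_1=V_3=\alpha\,\ee+\beta\,\vv,\qquad
V_2=V_4=t^4\alpha\,\ee+t^2\beta\,\vv. \]
Let $w_X$ be the $\vv$-coordinate of $W_X$, and write $w_\nu=w_{\{\nu\}}$. Then
$w_5=\cdots=w_9=w$. By (\ref{mobius}) we have $w_\nu\in\mathcal E$ and
$w_X\in\mathcal O$.

Set $(\kappa_1,\kappa_2,\kappa_3,\kappa_4)=(1,-t^{-2},-1,t^{-2})$. Let
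$\lambda\in M_0$ and $\chi\in\{0,1\}$. By Lemma \ref{scalars} we can choose the
$G_\nu$ so that
\[ \varepsilon_i=\lambda\kappa_iw,\qquad
\varepsilon_{4+i}=-\lambda\kappa_iw_i\quad(1\leq i\leq4),\qquad
\varepsilon_9=\chi\lambda^2. \]
Let $T_1=T_2$ have slope $s$, let $T_3=T_4$ have slope $s'$, and divide
(\ref{expansion}) by $b_1b_2b_3b_4$. The first sum becomes
\[ \lambda w\,(s-s')\,(V_1-t^{-2}V_2)=\lambda w\,(1-t^2)\,\alpha\,(s-s')\,\ee, \]
which has no $\vv$-coordinate. The second sum is independent of $s$ and $s'$. In
its $\vv$-coordinate the terms linear in $\lambda$ cancel, since
$\varepsilon_iw_i+\varepsilon_{4+i}w=0$. That coordinate is therefore
$\lambda^2Q(\lambda)$, where $Q$ is a polynomial over $\mathcal O$ independent of
$\lambda$. The two choices of $\chi$ give values of $Q(0)$ which differ by $w$,
and we choose $\chi$ so that $Q\neq0$.

Whenever $\lambda Q(\lambda)\neq0$, the slope of $P$ has the required form, with
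\[ B=\lambda\,Q_1(\lambda),\qquad Q_1=\frac{Q}{w\,(1-t^2)\,\alpha}. \]
By Lemma \ref{alpha} the coefficients of $Q_1$ lie in $\mathcal O$. So there is a
nonzero $\lambda_0\in M_0$ such that $Q_2=\lambda_0Q_1$ has coefficients in
$\Lambda$. Take $\zeta$ as in Lemma \ref{scalars} and
$\lambda=\lambda_0\mu\zeta^N$. Then $B=\mu\zeta^NQ_2(\lambda)$ belongs to
$\mu\Lambda$, and $B(z)\to0$ as $N\to\infty$. These values of $\lambda$ are
pairwise distinct, so $Q(\lambda)\neq0$ for large $N$.
\end{proof}

The following lemma, proved in Section \ref{lg}, assembles this local
information.

\begin{lemma}\label{localglobal}
Let $B_1,\ldots,B_n\in\Lambda$ be nonzero, and suppose that at each point $z$ of
the unit circle some $B_i$ satisfies $|B_i(z)|<1$. Let $D\subset\K$ contain $0$
and be stable under multiplication by $\pm t^{\pm1}$ and under the operations
$(d,d')\mapsto(d+d')/B_i$. Then $D$ is stable under multiplication by
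$\Lambda[B_1^{-1},\ldots,B_n^{-1}]$.
\end{lemma}

\noindent
\emph{End of the proof of Proposition \ref{slopes}.} Let $D$ be the set of
differences of two slopes. It contains $0$ and $\alpha/\beta$, and it is stable
under multiplication by $\pm t^{\pm1}$. Subtracting two slopes provided by Lemma
\ref{adder} shows that $(d+d')/B\in D$ for all $d,d'\in D$.

Fix a nonzero $\mu\in M$. By compactness of the circle, finitely many of the
elements $B\in\mu\Lambda$ from Lemma \ref{adder} satisfy the hypothesis of Lemma
\ref{localglobal}. Hence $D\supset(\alpha/\beta)\mu^{-1}\Lambda$. Since $\mu$ is
arbitrary and $\alpha/\beta$ is a unit of $\mathcal O$, we get
$D\supset\mathcal O$. One more application of Lemma \ref{adder} gives
$S\supset s_0+\mathcal O$ for some $s_0$.

It remains to prove that $\mathcal O=\K$. Take $k=4$ and a single plain tip of
type $1$, with braid $f$. Let $T_1$ have slope $s$, and let all the other
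elementary switches be $Y_1$. Then
\[ b(P)=b(T_1)\,(\beta s+w_1). \]
So for every $s\in S$ the element $\beta s+w_1$ is either $0$ or a unit of
$\mathcal O$. In particular $\beta s_0+w_1\in\mathcal O$. As $\beta$ is a unit,
$\beta s+w_1$ runs through all of $\mathcal O$ when $s$ runs through
$s_0+\mathcal O$. Thus $\mathcal O$ is a field containing $\Lambda$, and
$\mathcal O=\K$. \qed

\subsection{The local--global principle}\label{lg}

We prove Lemma \ref{localglobal}. Put
$\mathcal R=\Lambda[B_1^{-1},\ldots,B_n^{-1}]$ and fix $d\in D$. For $F\in\Lambda$
let $\|F\|_1$ be the sum of the absolute values of its coefficients. For
$\gamma\in\mathbb N^n$ write $B^\gamma=\prod_iB_i^{\gamma_i}$ and
$|\gamma|=\sum_i\gamma_i$. Then
\begin{equation}\label{tree}
\|F\|_1\leq2^{|\gamma|}\quad\Longrightarrow\quad d\,F/B^\gamma\in D.
\end{equation}
Indeed, if $\gamma=0$ then $F$ is $0$ or $\pm t^j$. Otherwise $F$ is a sum of two
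polynomials of norm at most $2^{|\gamma|-1}$, and we argue by induction.

For $x\in\mathcal R$ define
\[ \|x\|=\inf\Big\{\sum_\gamma2^{-|\gamma|}\|F_\gamma\|_1\;:\;
x=\sum_\gamma F_\gamma/B^\gamma\Big\}. \]
This is a submultiplicative seminorm, and $\|1\|$ is $0$ or $1$.

Suppose that $\|1\|=1$. Every nonzero commutative Banach ring carries a bounded
multiplicative seminorm (\cite{Ber}, Theorem 1.2.1). Applying this to the
separated completion of $\mathcal R$, we obtain a multiplicative seminorm
$|\cdot|$ on $\mathcal R$ with $|1|=1$ and $|x|\leq\|x\|$. It satisfies $|t|=1$
and $|B_i|\geq2$ for every $i$, and it induces an absolute value on the fraction
field of $\mathcal R$ modulo its kernel. If this absolute value is
non-archimedean, it is at most $1$ on $\Lambda$, which is impossible. If it is
archimedean, then by Ostrowski's theorem it is given on $\Lambda$ by
$F\mapsto|F(z)|^\epsilon$, for some $z\in\C$ and $\epsilon>0$. Then $|z|=1$ and
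$|B_i(z)|>1$ for all $i$, contrary to the hypothesis.

Therefore $\|1\|=0$. Choose an expression $1=\sum_\gamma F_\gamma/B^\gamma$ with
$\sum_\gamma2^{-|\gamma|}\|F_\gamma\|_1\leq1/2$, and let $L$ bound the $|\gamma|$
which occur. Raising it to the power $N$ gives
\[ 1=\sum_\gamma F_{N,\gamma}/B^\gamma,\qquad
\|F_{N,\gamma}\|_1\leq2^{|\gamma|-N}, \]
with at most $2^h$ terms, where $h=\lceil n\log_2(NL+1)\rceil$.

Let $x=F/B^{\gamma_0}$ be any element of $\mathcal R$. Since $h=O(\log N)$, we have
$\|F\|_1\|B_1\|_1^h\leq2^N$ for large $N$. By (\ref{tree}), each term of the sum
\[ d\,x\,B_1^h=\sum_\gamma d\,\frac{F\,B_1^h\,F_{N,\gamma}}{B^{\gamma+\gamma_0}} \]
then belongs to $D$. Pad the sum with zeros to $2^h$ terms, and combine them in $h$
rounds by the operation $(d',d'')\mapsto(d'+d'')/B_1$. The result is $dx$, so
$dx\in D$. \qed

\end{document}
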